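\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\diam}{diam}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fF}{\mathfrak{F}}

\title{Non-existence of geodesics for critical first-passage percolation and disconnection of the minimal spanning forest in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

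\begin{document}
\maketitle

\begin{abstract}
We consider first-passage percolation on $\Z^d$, $d\geq 11$, in which an edge has passage time $0$ with the critical probability $p_c$. We give explicit bounded i.i.d.\ passage times for which, with probability close to one, no path between two given distant vertices attains the first-passage time. Thus geodesics need not exist, which answers a question going back to Hammersley and Welsh. The main step is to prove, for $d\geq 11$, the conjecture of Newman and Stein [\emph{Phys. Rev. Lett.} \textbf{72} (1994) 2286--2289] that the minimal spanning forest of $\Z^d$ has infinitely many trees. We show that two vertices at distance $r$ lie in the same tree with probability at most $r^{6-d+o(1)}$. The proof studies chains of critical clusters joined by edges that are almost open.
\end{abstract}

\section{Introduction}

\subsection{The model and main results}

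First-passage percolation (FPP), due to Hammersley and Welsh \cite{HW65}, turns a lattice into a random pseudometric space; see \cite{ADH17}. When the set of zero passage times is critical or nearly so, an optimal route is a chain of large zero-time clusters. In the plane this picture is precise, and Yao \cite{Yao21} used it to prove that the near-critical limit shape is asymptotically a disk. The picture rests on circuits, which force long routes to meet. In higher dimensions there is no such mechanism, and the first question about the critical model, whether optimal routes exist at all, has remained open. We show that they need not.

Let $\{t(e)\}$ be i.i.d.\ nonnegative random variables with distribution function $F$, indexed by the nearest-neighbor edges of $\Z^d$. All paths in this paper are self-avoiding. For a set $\gamma$ of edges put $T(\gamma):=\sum_{e\in\gamma}t(e)$. The \textbf{first-passage time} between two vertices is
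\[
T(x,y):=\inf\{T(\gamma):\gamma\text{ is a path from $x$ to $y$}\},
\]
and a path that attains the infimum is a \textbf{geodesic}.

Let $p_c$ be the critical probability of bond percolation on $\Z^d$. Geodesics exist almost surely for every $F$ when $d=2$ \cite{WR78}. In every dimension they exist when $F(0)<p_c$ \cite{Kes86} and when $F(0)>p_c$ \cite{Zha95}. The remaining case, $d\geq3$ and $F(0)=p_c$, is posed as an open problem in Section 4.1 of \cite{ADH17}.

To describe our passage times, let $\{U(e)\}$ be i.i.d.\ \textbf{labels}, uniform on $[0,1]$. Call $e$ \textbf{open} if $U(e)\leq p_c$ and \textbf{closed} otherwise, and call
\[
X(e):=\max\{U(e)-p_c,0\}
\]
its \textbf{excess}. For $\beta>0$ set
\begin{equation}\label{weights}
t(e):=\varphi(X(e)),\qquad \varphi(0):=0,\qquad \varphi(u):=\exp(-\beta e^{1/u})\quad(u>0).
\end{equation}
These times take values in $[0,1]$. Their law has an atom of mass $p_c$ at $0$ and no other atom.

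\begin{theorem}\label{tFPP}
Let $d\geq11$ and $\epsilon\in(0,1)$. There exist $\beta_0$ and $r_0$ such that, for the passage times \eqref{weights} with any $\beta\geq\beta_0$,
\[
\PP[\text{there is a geodesic from $0$ to $y$}]\leq\epsilon\qquad\text{whenever }|y|\geq r_0.
\]
In particular, almost surely infinitely many pairs of vertices are joined by no geodesic.
\end{theorem}

The best route from $0$ to $y$ turns out to pass through infinity: each endpoint escapes in finite time, and the two escape routes never meet. These routes lie in the \textbf{minimal spanning forest} $\fF$, which consists of the edges $e$ whose endpoints are not joined by a path of edges with labels smaller than $U(e)$. Write $x\sim y$ if $x$ and $y$ belong to the same tree of $\fF$. Newman and Stein \cite{NS94,NS96} conjectured that $\fF$ has infinitely many trees in high dimensions. Most of the paper is devoted to proving this.

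\begin{theorem}\label{tMSF}
Let $d\geq11$ and $\epsilon>0$. There is a constant $C$ such that
\[
\PP[0\sim y]\leq C|y|^{6-d+\epsilon}\qquad\text{for all }y\neq0.
\]
In particular, the minimal spanning forest of $\Z^d$ almost surely has infinitely many trees.
\end{theorem}

\begin{remark}
Newman and Stein showed that the ground states of their highly disordered spin glass are obtained by choosing one sign for each tree of $\fF$. By Theorem \ref{tMSF}, that model has uncountably many ground states when $d\geq11$.
\end{remark}

\begin{remark}
Newman and Stein proposed $8$ as the critical dimension. Jackson and Read \cite{JR10} argued that it is $6$, the trees being six-dimensional. Theorem \ref{tMSF} gives the upper bound in the latter prediction: the tree of the origin has on average at most $r^{6+o(1)}$ vertices within distance $r$. We do not prove a matching lower bound, and we prove nothing for $3\leq d\leq10$. The assumption $d\geq11$ is needed for the results quoted in Section \ref{classic} and, separately, in Lemma \ref{regular}.
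\end{remark}

\begin{remark}
Theorem \ref{tFPP} cannot hold for every critical distribution, since for Bernoulli times the infimum is over a set of nonnegative integers. We do not determine exactly which distributions admit geodesics.
\end{remark}

\subsection{Strategy of proof}

The usual obstacle is that $\fF$ is built from finite clusters of slightly supercritical percolation, which are hard to control. We work only with critical clusters, and with the closed edges of small excess between them.

\textbf{Step 1.} \emph{Large clusters have larger neighbors.} Two distinct critical clusters interact weakly: their mutual Green energy is at most polylogarithmic. So each cluster that we reveal blocks only a few of the ways out of a given large cluster, and we can make many fresh attempts to leave it. It follows that a cluster with $V$ vertices is joined to infinity by edges of excess at most $V^{-1/2+o(1)}$, except with a probability that decays faster than any power of $V$.

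\textbf{Step 2.} \emph{Invasion becomes critical at the mean-field rate.} The forest $\fF$ is the union of the invasion trees, and invasion proceeds one critical cluster at a time. If it has crossed many edges of small excess, then it has found a large volume. By Step 1 this volume gives access to edges of still smaller excess. An induction shows that, for an invasion started in a large cluster, all edges crossed after the $n$th cluster have excess at most $n^{-1+o(1)}$.

\textbf{Step 3.} \emph{Two invasions rarely meet.} Consider a path of $\fF$ between two distant vertices, and let $R$ be its largest displacement inside one cluster. We find a subpath made of one long open connection and a subcritical remainder, each of whose ends is the entry point of one of the first $R^{2+o(1)}$ clusters of an invasion. The Markov property bounds the probability of this by $R^{4+o(1)}R^{2-d}$, which gives Theorem \ref{tMSF}. Theorem \ref{tFPP} follows by comparing each finite path with two disjoint rays of $\fF$.

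\subsection{Relations to previous works}

We first recall what is known about the two models.

\begin{itemize}
\item \emph{Planar critical and near-critical FPP.} Chayes, Chayes and Durrett \cite{CCD86} found the order of the passage time for Bernoulli weights at and near $p_c$. On the triangular lattice Yao \cite{Yao19,Yao21} obtained exact asymptotics, and studied the graph whose vertices are the zero-time clusters. Zhang \cite{Zha99} discovered that the passage time to infinity can be finite at $p_c$. Damron, Lam and Wang \cite{DLW17} found the exact criterion for this by comparing FPP with invasion percolation.
\item \emph{Minimal spanning forests.} The forest is a single tree on $\Z^2$ \cite{CCN85,AM94} and on two-dimensional slabs \cite{NTW17}. Its general theory is developed in \cite{Ale95,LPS06}, and its planar scaling limit was constructed by Garban, Pete and Schramm \cite{GPS18}. Invasion on regular trees, the mean-field case, is analysed in \cite{AGHS08}. We know of no earlier proof that the forest of $\Z^d$ is disconnected for some $d$.
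\end{itemize}

Several of our ideas come from earlier work.

\begin{itemize}
\item The description of optimal paths as chains of clusters is the one used in \cite{GPS18,Yao19,Yao21}. The principle that very widely spread weights reduce an optimization problem to invasion percolation is that of \cite{NS94,NS96}.
\item The first half of Lemma \ref{regular} is a volume bound of Aizenman \cite{Aiz97}. Extending a cluster from its regular points after a local modification is a method of Kozma and Nachmias \cite{KN11}. Lemma \ref{escape} uses the ghost field, as in \cite{AB87}.
\end{itemize}

The scaling limit of high-dimensional critical clusters was recently obtained by Blanc-Renaudie and Hutchcroft \cite{BH26}. We do not use it.

\subsection{Organization of the paper}

Section \ref{pre} fixes notation and states the results that we quote. Sections \ref{neighbors} and \ref{invasion} carry out Steps 1 and 2. Both theorems are proved in Section \ref{final}.

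\section{Notation and preliminaries}\label{pre}

From now on $d\geq11$, and $\delta\in(0,1/10)$ is a fixed parameter. The letters $c,C$ denote positive constants that depend only on $d$ and $\delta$, and whose values vary. We write $|x|$ for the supremum norm of a vertex and $|A|$ for the size of a set. Put $\Lambda_r(x):=\{v\in\Z^d:|v-x|\leq r\}$ and $\Lambda_r:=\Lambda_r(0)$. An edge \textbf{touches} $A$ if it has an endpoint in $A$, and $\partial A$ is the set of edges with exactly one endpoint in $A$.

An event depending on a parameter $n$ is \textbf{negligible} in $n$ if its probability is $O(n^{-k})$ for every $k$. This property survives a union over polynomially many translates, and a union over the parameters $n,2n,4n,\ldots$. When proving it we always assume that $n$ is large.

The \textbf{cluster} $\cC(x)$ is the set of vertices joined to $x$ by an open path, and $\tau(x):=\PP[x\in\cC(0)]$. An \textbf{$\epsilon$-edge} is an edge, open or closed, of excess at most $\epsilon$. We write $A\to_\epsilon\infty$ if an infinite path of $\epsilon$-edges starts in $A$. Let
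\[
g_k(x):=(1+|x|)^{2k-d}\quad(k=1,2,3),\qquad \Phi_A(w):=\sum_{v\in A}g_1(w-v).
\]
We use the elementary convolution bounds $g_1*g_1\leq Cg_2$ and $g_1*g_2\leq Cg_3$.

To \textbf{reveal} a cluster is to find out which of the edges touching it are open. Suppose that an algorithm has revealed finitely many clusters, with union $S$, and has read the excesses of some closed edges touching $S$. Given this information, the labels of the edges not touching $S$ are uniform on $[0,1]$, the unread excesses of closed edges touching $S$ are uniform on $(0,1-p_c]$, and all these variables are independent. We call this the \textbf{Markov property}. Note that $p_c<1/2$.

\subsection{Classical results for high-dimensional percolation}\label{classic}

Besides the Harris and BK inequalities (see \cite{Gri99}), we use the following results.

\begin{enumerate}[(i)]
\item \emph{Two-point function} \cite{Har08,FH17}. We have $\tau\leq Cg_1$.
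\item \emph{Volume tail} \cite{BA91,HS90,FH17}. For $V\geq1$, we have $cV^{-1/2}\leq\PP[|\cC(0)|\geq V]\leq CV^{-1/2}$. Hence all clusters are finite, and
\begin{equation}\label{volume}
\EE[|\cC(0)|\wedge V]\leq C\sqrt V,\qquad \EE[1-e^{-h|\cC(0)|}]\geq c\sqrt h\quad(0<h\leq1).
\end{equation}
\item \emph{One-arm bound} \cite{KN11}. For $r\geq1$,
\begin{equation}\label{arm}
\PP[\diam\cC(0)\geq r]\leq Cr^{-2}.
\end{equation}
\item \emph{Volume of a long cluster} \cite{CHS23}. For $r\geq1$,
\begin{equation}\label{long}
\PP[\diam\cC(0)\geq r,\ |\cC(0)|\leq r^{4-\delta}]\leq C\exp(-cr^{\delta/3}).
\end{equation}
We only use that this event is negligible in $r$.
\item \emph{Tree-graph inequality} \cite{AN84}. For $j\geq2$, the probability that $v_1,\ldots,v_j\in\cC(x)$ is at most a sum over the $(2j-3)!!$ trees with leaves $x,v_1,\ldots,v_j$ and internal vertices of degree three. Each tree contributes the product of $\tau$ over its edges, summed over all positions in $\Z^d$ of its internal vertices.
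\item \emph{Hammersley's bound} \cite{Ham57}. For each integer $r\geq1$,
\begin{equation}\label{hammersley}
\sum_{|v|=r}\PP[\text{an open path in $\Lambda_r$ joins $0$ to $v$}]\geq1.
\end{equation}
\item\label{unique} \emph{Local uniqueness} \cite{Cer15,DKT21}. There is an integer $a=a(d)$ with the following property. Consider the graph formed by the edges in $\Lambda_{r^a}$ with label at most $p$. The probability that two of its components each meet both $\Lambda_r$ and $\{v:|v|=r^a\}$ tends to $0$ as $r\to\infty$, uniformly in $p\in[p_c,1/2]$.
\end{enumerate}

\subsection{Basic properties of invasion}

The \textbf{invasion} from $x$ starts with the vertex set $\{x\}$. At each step it adds the boundary edge of smallest label, together with its outer endpoint. This produces an infinite tree $\cI(x)$. Almost surely on $\Z^d$,
\begin{equation}\label{forest}
\fF=\bigcup_x\cI(x),\qquad\text{and $x\sim y$ if and only if $\cI(x)$ and $\cI(y)$ share a vertex;}
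\end{equation}
see \cite{Ale95,NS96} and Section 3 of \cite{LPS06}.

Once the invasion enters a cluster, it adds the whole cluster, through open edges, before it crosses another closed edge. So we may describe it as follows. Put $A_{-1}:=\emptyset$ and $u_0:=x$. For $n\geq0$ let
\[
K_n:=\cC(u_n),\qquad A_n:=A_{n-1}\cup K_n,
\]
let $e_{n+1}$ be the edge of $\partial A_n$ with smallest label, and let $u_{n+1}$ be its endpoint outside $A_n$. We write $K_n(x)$, $u_n(x)$ and so on when the starting point matters; otherwise it is $0$.

The point $u_n$ is found by revealing $K_0,\ldots,K_{n-1}$ and reading excesses of edges that touch them. Given this information, $K_n$ is stochastically dominated by an unconditioned cluster of $u_n$. Each $A_n$ spans a subtree of $\cI(x)$. A path from $x$ in $\cI(x)$ visits clusters in increasing order of index, enters $K_n$ through $e_n$ at $u_n$, and avoids $A_{n-1}$ from $u_n$ on.

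If a vertex $v$ with $\{v\}\to_\epsilon\infty$ has been added, then the boundary contains an $\epsilon$-edge at all later times, so only $\epsilon$-edges are added afterwards. Thus, with $h_n:=\inf\{\epsilon:A_n\to_\epsilon\infty\}$,
\begin{equation}\label{level}
X(e_j)\leq h_n\qquad\text{for all }j>n.
\end{equation}

\subsection{Subcritical chains}

For $\rho\geq1$ and $\epsilon>0$, a \textbf{$(\rho,\epsilon)$-link} is an open path whose endpoints are at distance at most $\rho$, followed by a closed $\epsilon$-edge. The open path may be a single vertex. Let $\cP$ be a set of one or two pairs $(\rho,\epsilon)$. A \textbf{$\cP$-chain} of length $l\geq0$ is a path made of $l$ consecutive links with parameters in $\cP$. A \textbf{$(\cP,r)$-bridge} from $a$ to $b$ is a path made of a $\cP$-chain from $a$, an open path whose endpoints are at distance at least $r$, and the reversal of a $\cP$-chain from $b$.

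\begin{lemma}\label{chains}
There is $c_*>0$ such that, if $\epsilon\rho^2\leq c_*$ for all $(\rho,\epsilon)\in\cP$, then for all $a,b$, $l\geq0$ and $r\geq1$,
\begin{align*}
\PP[\text{there is a $\cP$-chain of length $l$ from $a$}]&\leq2^{-l},\\
\PP[\text{there is a $(\cP,r)$-bridge from $a$ to $b$}]&\leq Cr^{2-d}.
\end{align*}
\end{lemma}

\begin{proof}
Fix the closed edges of the path and the parameters of its links. The open pieces are disjoint and avoid these edges. By independence and the BK inequality, the probability is at most a product with one factor $\epsilon$ for each closed edge and one factor $\tau$ for each open piece. Summing over the possibilities for one link with a given starting point gives at most
\[
\sum_{(\rho,\epsilon)\in\cP}2d\,\epsilon\sum_{|v|\leq\rho}\tau(v)\leq Cc_*\leq\tfrac12
\]
if $c_*$ is small. This proves the first bound. For the second, bound the factor of the middle open path by $Cr^{2-d}$, and then sum over the two chains and their lengths.
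\end{proof}

\section{Neighbors of large critical clusters}\label{neighbors}

\subsection{Interaction of two clusters}

\begin{lemma}\label{moment}
Let $\nu:\Z^d\to[0,\infty)$ be nonzero and finitely supported. For all $x\in\Z^d$ and $\lambda\geq0$,
\[
\PP\bigg[\sum_{v\in\cC(x)}(g_1*\nu)(v)\geq\lambda\|g_3*\nu\|_\infty\bigg]\leq Ce^{-c\lambda}.
\]
\end{lemma}

\begin{proof}
Let $Z$ be the sum in question. Put $\psi:=g_2*\nu$ and $M:=\|g_3*\nu\|_\infty$, so that $\psi\leq M$ and $g_1*\psi\leq CM$. For all $x,w,u$,
\begin{equation}\label{threeG}
g_1(x-w)g_2(w-u)\leq Cg_2(x-u)\big[g_1(x-w)+g_1(w-u)\big].
\end{equation}
Indeed, if $|w-u|\geq|x-u|/2$, then $g_2(w-u)\leq Cg_2(x-u)$. Otherwise $g_1(x-w)\leq Cg_1(x-u)$ and $g_2(w-u)\leq(1+|x-u|)^2g_1(w-u)$. Multiplying \eqref{threeG} by $\psi(w)\nu(u)$ and summing over $w$ and $u$ gives the second of the bounds
\[
\tau*(g_1*\nu)\leq C\psi,\qquad \tau*(\psi^2)\leq CM\psi,
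\]
and the first is immediate.

Apply the tree-graph inequality to $\EE Z^j$, root each tree at $x$, and sum from the leaves towards the root. By the two bounds and induction, a branch with $i$ leaves that hangs from a point $w$ contributes at most $C^{2i-1}M^{i-1}\psi(w)$. Since $(2j-3)!!\leq2^jj!$, we obtain $\EE Z^j\leq j!\,(CM)^j$ for all $j\geq1$. Hence $\EE e^{cZ/M}\leq2$, and the lemma follows.
\end{proof}

Given $n$, put $L:=(\log n)^2$. A finite set $K$ is \textbf{thin} if
\[
|K\cap\Lambda_r(v)|\leq Lr^4\qquad\text{for all $v\in\Z^d$ and all integers $r\geq1$}.
\]
Let $\mathcal R_n$ be the event that every cluster $K$ that meets $\Lambda_{n^4}$ and has at most $n^2$ vertices is thin and satisfies
\begin{equation}\label{energy}
\sum_{u\in K}\Phi_{K'}(u)\leq L^2\qquad\text{for every other cluster $K'$ that meets $\Lambda_{n^4}$}.
\end{equation}

\begin{lemma}\label{regular}
The complement of $\mathcal R_n$ is negligible in $n$.
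\end{lemma}

\begin{proof}
Take $\nu=r^{-2}\mathbf 1_{\Lambda_r(v)}$ in Lemma \ref{moment}. Then $g_1*\nu\geq c$ on $\Lambda_r(v)$ and $\|g_3*\nu\|_\infty\leq Cr^4$. So
\[
\PP[|\cC(x)\cap\Lambda_r(v)|>Lr^4]\leq Ce^{-cL}.
\]
To check thinness of the clusters in question we need only $x\in\Lambda_{n^4}$, $r\leq n$ and $v\in\Lambda_{3n^4}$. These are polynomially many choices.

Next, condition on $\cC(x)=K$ with $K$ thin, and let $x'\notin K$. The cluster $K'=\cC(x')$ is then dominated by an unconditioned cluster. Since $d>10$, a sum over dyadic shells gives
\[
\|g_3*\mathbf 1_K\|_\infty\leq CL\sum_{i\geq0}2^{i(10-d)}\leq CL.
\]
The sum in \eqref{energy} equals $\sum_{v\in K'}(g_1*\mathbf 1_K)(v)$. By Lemma \ref{moment} it exceeds $L^2$ with conditional probability at most $Ce^{-cL}$. A union bound over $x,x'\in\Lambda_{n^4}$ completes the proof.
\end{proof}

\subsection{Exits}

For $w\notin S$, let $\cC^S(w)$ be the cluster of $w$ after the edges touching $S$ have been deleted.

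\begin{lemma}\label{escape}
There is $c_0\in(0,1)$ such that, if $S$ is finite and $\Phi_S(w)\leq c_0$, then $w\notin S$ and
\[
\PP[|\cC^S(w)|\geq V]\geq cV^{-1/2}\qquad\text{for all }V\geq1.
\]
\end{lemma}

\begin{proof}
We have $w\notin S$ because $g_1(0)=1$. Color each vertex green independently with probability $1-e^{-h}$, where $h\leq1$. Let $q$ and $q^S$ be the probabilities that $\cC(w)$ and $\cC^S(w)$ contain a green vertex. If $\cC(w)$ does and $\cC^S(w)$ does not, then for some $v\in S$ there are edge-disjoint open paths from $w$ to $v$ and from $v$ to a green vertex. The BK inequality gives $q-q^S\leq C\Phi_S(w)q$. For small $c_0$ we get, by \eqref{volume},
\[
c\sqrt h\leq q/2\leq q^S\leq\PP[|\cC^S(w)|\geq V]+Ch\sqrt V.
\]
Take $h=\eta/V$ with a small constant $\eta$.
\end{proof}

We now equip each thin set $K$ with many ways out. Put $s:=\lceil\sqrt{\log n}\,\rceil$. For $u\in K$, the average of $\Phi_K$ over $\Lambda_s(u)$ is at most
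\[
C\sum_{v\in K}(s+|v-u|)^{2-d}\leq CLs^{6-d}\leq C(\log n)^{-1/2}.
\]
So for large $n$ there is $w\in\Lambda_s(u)$ with $\Phi_K(w)\leq c_0/2$. Let $\pi$ be a shortest lattice path from $w$ to $K$, and let $e$ be its last edge. Then $\pi$ has at most $ds$ edges, and only its last vertex is in $K$.

Choose a maximal subset of $K$ whose points are at mutual distance more than $4ds$, and one such triple $(w,\pi,e)$ for each point $u$ of this subset. All choices are made by a deterministic rule depending only on $K$ and $n$. We call these triples the \textbf{exits} of $K$. Their paths are disjoint, and there are at least $c|K|s^{-d}$ of them. Since $g_1(w-v)\leq Cs^dg_1(u-v)$ when $|w-u|\leq s$, every set $K'$ satisfies
\begin{equation}\label{exitsum}
\sum_{\text{exits }(w,\pi,e)\text{ of }K}\Phi_{K'}(w)\leq Cs^d\sum_{u\in K}\Phi_{K'}(u).
\end{equation}

\subsection{Finding a larger cluster}

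For $0\leq k\leq n$, let $\mathcal B_{k,n}$ be the event that the invasion from $0$ has the following three properties.
\begin{enumerate}[(B1)]
\item Each of $K_0,\ldots,K_k$ has at most $n^2$ vertices.
\item Those among them with at least $n^{6/5}$ vertices have total size at least $n^{2-\delta}/\log n$.
\item No $n^{-1+\delta}$-edge joins a vertex of $A_k$ to a cluster with at least $n^{2-\delta/2}$ vertices.
\end{enumerate}

\begin{proposition}\label{trial}
The event $\mathcal B_{k,n}$ is negligible in $n$, uniformly in $0\leq k\leq n$.
\end{proposition}

\begin{proof}
Put $\epsilon:=n^{-1+\delta}$, $V:=n^{2-\delta/2}$ and $N:=\lceil n^{2-9\delta/8}\rceil$. We run the invasion and make some additional tests on the side; they do not affect its course. At any moment, $S$ denotes the union of all clusters revealed so far. For $j=0,\ldots,k$ we do the following.
\begin{enumerate}[(a)]
\item Read the excesses on $\partial A_{j-1}$, which determines $u_j$. Reveal $K_j$, unless this was already done.
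\item If $K_j$ is thin and $|K_j|\geq n^{6/5}$, examine its exits one after another. An exit $(w,\pi,e)$ is \textbf{free} if $\Phi_{S\setminus K_j}(w)\leq s^{-d}$ at the moment when it is examined. If it is free and fewer than $N$ trials have been made, make a \textbf{trial}: read $X(e)$, and reveal $\cC(w)$ if $X(e)\leq\epsilon$.
\end{enumerate}
A trial \textbf{succeeds} if $X(e)\leq\epsilon$, all other edges of $\pi$ are open, and $|\cC(w)|\geq V$. Whether it succeeds is known at its end. A successful trial contradicts (B3).

Consider the state of the algorithm just before a trial. As $(1+ds)^{2-d}>s^{-d}$ for large $n$, no vertex of $S\setminus K_j$ is within distance $ds$ of $w$. Hence only the last vertex of $\pi$ is in $S$. The edge $e$ is closed. Its excess is unread, because every excess read so far belongs to an edge touching $A_{j-1}$ or to another exit of $K_j$. Moreover $\Phi_S(w)\leq c_0$, and $\cC(w)=\cC^S(w)$. By the Markov property, the Harris inequality and Lemma \ref{escape}, the conditional probability of success is at least
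\[
\epsilon\cdot p_c^{ds}\cdot cV^{-1/2}=n^{-2+5\delta/4-o(1)}.
\]
So the probability that $N$ trials are made and all fail is at most $\exp(-n^{\delta/8-o(1)})$.

Each trial reveals a cluster with conditional probability at most $2\epsilon$, and $2\epsilon N=o(n)$. So it is also negligible that more than $n$ trials reveal a cluster.

It remains to show that $N$ trials are made whenever $\mathcal B_{k,n}\cap\mathcal R_n$ occurs and at most $n$ trials reveal a cluster. In that case at most $2n+1$ clusters are ever revealed, and by (B1) they all meet $\Lambda_{n^4}$. Let $|K_j|\geq n^{6/5}$. Then $K_j$ is thin. By \eqref{exitsum} and \eqref{energy}, the number of its exits that are not free is at most
\[
s^d\cdot2n\cdot Cs^dL^2=n^{1+o(1)},
\]
which is less than half the number of its exits. By (B2), the total number of free exits is therefore at least $cs^{-d}n^{2-\delta}/\log n\geq N$. Lemma \ref{regular} completes the proof.
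\end{proof}

\begin{corollary}\label{ray}
The event that $|\cC(0)|\geq n^{2-\delta}$ but $\cC(0)\to_{n^{-1+\delta}}\infty$ fails is negligible in $n$.
\end{corollary}

\begin{proof}
Let $n_i:=2^in$. Outside a negligible event, no translate of $\mathcal B_{0,n_i}$ by a vertex of $\Lambda_{n_i^2}$ occurs, for any $i\geq0$. Assume this, and that $|\cC(0)|\geq n^{2-\delta}$. We construct clusters $H_i$ that have at least $n_i^{2-\delta}$ vertices, meet $\Lambda_{n_i^2}$, and are joined to $0$ by $n^{-1+\delta}$-edges.

Take $H_0=\cC(0)$. If $|H_i|\geq n_{i+1}^{2-\delta}$, take $H_{i+1}=H_i$. Otherwise $|H_i|\leq n_i^2$, so (B1) and (B2) hold for $H_i$ with parameters $(0,n_i)$, and (B3) must fail. Thus an $n_i^{-1+\delta}$-edge joins $H_i$ to a cluster $H_{i+1}$ with at least $n_i^{2-\delta/2}\geq n_{i+1}^{2-\delta}$ vertices. This cluster meets $\Lambda_{2n_i^2}$. Since $|H_i|\to\infty$, the $n^{-1+\delta}$-edges join $0$ to infinitely many vertices.
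\end{proof}

\section{Invasion along chains of clusters}\label{invasion}

\subsection{Reaching a large cluster}

For an integer $r\geq1$, put $m(r):=\lfloor r^{1/(4d)}\rfloor$.

\begin{lemma}\label{seed}
Outside an event negligible in $r$, the invasion from $0$ adds a vertex $z\in\Lambda_r$ with $|\cC(z)|\geq m(r)^2$ before it adds any vertex outside $\Lambda_r$.
\end{lemma}

\begin{proof}
Put $V:=m(r)^2$ and $r_i:=i(2V+1)$ for $i\geq1$. Let $v_i$ be the first vertex of norm $r_i$ that is added. It is determined by the labels of the edges touching $\Lambda_{r_i-1}$; condition on these labels.

By \eqref{hammersley} and symmetry, we can choose a translate $Q_i$ of $\Lambda_V$ that contains $v_i$ and is disjoint from $\Lambda_{r_i-1}$, such that an open path in $Q_i$ joins $v_i$ to the center of $Q_i$ with conditional probability at least $cV^{1-d}$. If it does, then $|\cC(v_i)|\geq V$. Since $Q_i\subset\Lambda_{r_{i+1}-1}$, the outcome is determined by the labels on which we condition next. So all attempts with $r_i\leq r$ fail with probability at most $\exp(-crV^{-d})\leq\exp(-c\sqrt r)$.
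\end{proof}

\subsection{Invasion from a large cluster}

\begin{definition}
A vertex $z$ is \textbf{$m$-good} if the following hold for every $n\geq m$.
\begin{enumerate}[(G1)]
\item $h_n(z)\leq2n^{-1+\delta}$.
\item Every path from $z$ in $\cI(z)$ meets at most $m+n^{5\delta}$ of the clusters $K_0(z),\ldots,K_n(z)$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{good}
The event that $|\cC(0)|\geq m^2$ and $0$ is not $m$-good is negligible in $m$.
\end{proposition}

\begin{proof}
We first show that, for even $n$, the event
\begin{equation}\label{step}
\{h_{n/2}\leq(n/2)^{-1+\delta},\ h_n>n^{-1+\delta}\}
\end{equation}
is negligible in $n$.

List the excesses of closed edges in the order in which the invasion first reads them. They are i.i.d.\ and uniform on $(0,1-p_c]$. Among the first $n^{2-\delta}/16$ of them, the expected number that are at most $2n^{-1+\delta}$ is at most $n/4$. So outside a negligible event there are fewer than $n/2$ such values. On the event \eqref{step}, the edges $e_{n/2+1},\ldots,e_n$ supply $n/2$ such values, by \eqref{level}, and they are among the first $2d|A_n|$ edges read. We may therefore assume that
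\[
|A_n|\geq n^{2-\delta}/(32d).
\]

Little of this volume comes from small clusters. Let $Y_j:=|K_j|\wedge n^{6/5}$. By \eqref{volume}, the conditional mean of $Y_j$ given the earlier steps is at most $Cn^{3/5}$. Hence that of $\exp(n^{-6/5}Y_j)$ is at most $1+Cn^{-3/5}$, and
\[
\PP[Y_0+\cdots+Y_n\geq n^{17/10}]\leq\exp(Cn^{2/5}-n^{1/2}).
\]
So we may assume that (B2) holds with $k=n$.

By Proposition \ref{trial}, we may then assume that (B1) or (B3) fails. If (B1) fails, let $H$ be the first $K_j$ with more than $n^2$ vertices. If (B1) holds, let $H$ be a cluster that violates (B3). In both cases $H$ meets $\Lambda_{n^4}$, has at least $n^{2-\delta}$ vertices, and is contained in $A_n$ or joined to it by an $n^{-1+\delta}$-edge. By Corollary \ref{ray} and a union bound over $\Lambda_{n^4}$, we have $H\to_{n^{-1+\delta}}\infty$ outside a negligible event. Then $h_n\leq n^{-1+\delta}$. This proves that \eqref{step} is negligible.

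Now suppose that $|\cC(0)|\geq m^2$. In what follows we discard events that are negligible in $m$. Corollary \ref{ray} gives $h_m\leq m^{-1+\delta}$. By \eqref{step} and induction, $h_n\leq n^{-1+\delta}$ for all $n\in\{m,2m,4m,\ldots\}$. As $h_n$ is nonincreasing, (G1) follows.

For (G2), let $n\in\{m,2m,4m,\ldots\}$, and call a cluster wide if its diameter exceeds $n^{1/2-\delta}$. By \eqref{arm}, each $K_j$ is wide with conditional probability at most $Cn^{-1+2\delta}$. So we may assume that at most $n^{3\delta}$ of $K_0,\ldots,K_{2n}$ are wide. Put
\[
\cP:=\{(n^{1/2-\delta},n^{-1+\delta})\},\qquad l:=\lceil n^\delta\rceil.
\]
By the Markov property and Lemma \ref{chains}, the probability that for some $j\leq2n$ there is a $\cP$-chain of length $l$ from $u_j$ that avoids $A_{j-1}$ is at most $(2n+1)2^{-l}$. So we may assume that there is no such chain.

Take a path from $0$ in $\cI(0)$. The clusters $K_j$ with $n<j\leq2n$ that it meets are consecutive along it, and by \eqref{level} they are separated by $n^{-1+\delta}$-edges. Hence any $l+1$ consecutive ones include a wide one, and there are at most $Cn^{4\delta}$ of them. Summing over the dyadic values of $n$ gives (G2) for large $m$.
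\end{proof}

\section{Disconnection of the forest and absence of geodesics}\label{final}

\subsection{Proof of Theorem \ref{tMSF}}

Take $\delta<1/(100d)$, and let $D:=|y|$ be large. Put $r:=\lfloor D^\delta\rfloor$ and $m:=m(r)$. By Lemma \ref{seed}, Proposition \ref{good} and a union bound, outside an event negligible in $D$ the tree $\cI(0)$ contains an $m$-good vertex $z\in\Lambda_r$, and $\cI(y)$ contains an $m$-good vertex $z'\in\Lambda_r(y)$. If $0\sim y$, then $z\sim z'$.

There are at most $CD^{2d\delta}$ pairs $(z,z')$, and $\delta$ is arbitrarily small. So it suffices to prove, for each fixed pair, that
\begin{equation}\label{goal}
\PP[z\sim z',\text{ and both are $m$-good}]\leq CD^{(1-20\delta)(6-d+3d\delta)}.
\end{equation}
Assume that the event in \eqref{goal} occurs.

\medskip
\textbf{Step 1.} \emph{Decomposition of the path.} Let $\gamma$ be the path of $\fF$ from $z$ to $z'$. Each cluster is spanned by a subtree of open edges of $\fF$. So $\gamma$ passes through distinct clusters $H_0,\ldots,H_k$, crosses $H_l$ along an open path from $a_l$ to $b_l$, and goes from $b_{l-1}$ to $a_l$ by a closed edge $f_l$. We call $|a_l-b_l|$ the \textbf{span} of $H_l$.

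By \eqref{forest}, the subtrees $\cI(z)$ and $\cI(z')$ of $\fF$ meet, so they share a vertex of $\gamma$. Let this vertex lie in $H_q$. For $l\leq q$ we have
\[
H_l=K_{\sigma(l)}(z),\qquad a_l=u_{\sigma(l)}(z),
\]
with $\sigma$ increasing, and $\gamma$ avoids $A_{\sigma(l)-1}(z)$ from $a_l$ on. For $l\geq q$ we have
\[
H_l=K_{\sigma'(l)}(z'),\qquad b_l=u_{\sigma'(l)}(z'),
\]
with $\sigma'$ decreasing, and $\gamma$ avoids $A_{\sigma'(l)-1}(z')$ up to $b_l$.

Let $R_0$ be the smallest power of $2$ that is at least $D^{1-20\delta}$. Let $R$ be the smallest power of $2$ that is at least $R_0$ and at least every span. Define
\[
N_R:=\lceil R^{2+4\delta}\rceil,\qquad \cP_R:=\{(R,R^{-2-\delta}),\ (R^{1-2\delta},R^{-2+2\delta})\}.
\]
Lemma \ref{chains} applies to $\cP_R$ when $D$ is large. Let
\[
i:=\max\{l\leq q:\sigma(l)\leq N_R\},\qquad j:=\min\{l\geq q:\sigma'(l)\leq N_R\}.
\]
Each edge $f_l$ with $i<l\leq j$ equals $e_n(z)$ or $e_n(z')$ for some $n>N_R$. By \eqref{level} and (G1),
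\begin{equation}\label{late}
X(f_l)\leq2N_R^{-1+\delta}\leq R^{-2-\delta}\qquad\text{for }i<l\leq j.
\end{equation}

\medskip
\textbf{Step 2.} \emph{The case $R=R_0$.} Here $k+1\geq|z-z'|/(R_0+1)\geq cD^{20\delta}$. By (G2), both $i+1$ and $k-j+1$ are at most $m+N_{R_0}^{5\delta}\leq2D^{12\delta}$. Hence $j-i\geq D^\delta$. By \eqref{late}, for some $n\leq N_{R_0}$ there is a $\cP_{R_0}$-chain of length $\lceil D^\delta\rceil$ from $u_n(z)$ that avoids $A_{n-1}(z)$. By the Markov property and Lemma \ref{chains}, this event is negligible in $D$.

\medskip
\textbf{Step 3.} \emph{The case $R>R_0$.} Fix the value of $R$. Some cluster $H_{l^*}$ has span greater than $R/2$. Let $\mathcal D_R$ be the event that every cluster $H$ of diameter greater than $R/2$ that meets $\Lambda_{R^4}(z)\cup\Lambda_{R^4}(z')$ satisfies $H\to_{R^{-2+2\delta}}\infty$. By \eqref{long} and Corollary \ref{ray} with $n=R^2$, the complement of $\mathcal D_R$ is negligible in $R$.

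Let $\mathcal E_R$ be the event that, for some $n,n'\leq N_R$, there is a $(\cP_R,R^{1-2\delta})$-bridge from $u_n(z)$ to $u_{n'}(z')$ that avoids $A_{n-1}(z)\cup A_{n'-1}(z')$. We claim that $\mathcal E_R$ occurs if $\mathcal D_R$ does.

If $i\leq l^*\leq j$, then by \eqref{late} the part of $\gamma$ from $a_i$ to $b_j$ is such a bridge.

Suppose that $l^*<i$; the case $l^*>j$ is symmetric. Since $l^*\leq N_R$ and all spans are at most $R$, the cluster $H_{l^*}$ meets $\Lambda_{R^4}(z)$. By $\mathcal D_R$ and \eqref{level},
\[
X(f_l)\leq R^{-2+2\delta}\qquad\text{for }l^*<l\leq i.
\]
Let $i'\in[l^*,i]$ be the largest index at most $i$ for which the span of $H_{i'}$ is at least $R^{1-2\delta}$. Read $\gamma$ backwards from $b_j$, and pair the open path in $H_l$ with the edge $f_l$. For $i<l\leq j$ this pair is an $(R,R^{-2-\delta})$-link. For $i'<l\leq i$ it is an $(R^{1-2\delta},R^{-2+2\delta})$-link. So the part of $\gamma$ from $a_{i'}$ to $b_j$ is a bridge as required, with its first chain of length $0$. This proves the claim.

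For fixed $n,n'$, run the two invasions until $u_n(z)$ and $u_{n'}(z')$ are determined. This inspects only edges touching $A_{n-1}(z)\cup A_{n'-1}(z')$. By the Markov property and Lemma \ref{chains},
\[
\PP[\mathcal E_R]\leq C(N_R+1)^2R^{(1-2\delta)(2-d)}\leq CR^{6-d+3d\delta}.
\]
Summing $\PP[\mathcal E_R]+\PP[\mathcal D_R^c]$ over the powers of two $R>R_0$ gives \eqref{goal}, and with it the bound in the theorem.

Finally, fix $k$ and take $k$ vertices whose mutual distances tend to infinity. They lie in distinct trees with probability tending to one. So $\fF$ has at least $k$ trees almost surely, for every $k$.\qed

\subsection{Proof of Theorem \ref{tFPP}}

For $n\geq1$ let $X_n(x):=X(e_n(x))$, and let $X_n'(x)$ be the second smallest excess on $\partial A_{n-1}(x)$. Put $\kappa:=15d^2$ and
\[
M(x):=1+\sum_{n\geq1}X_n(x)^\kappa+\sup_{n\geq1}\frac{X_n(x)^\kappa}{X'_n(x)-X_n(x)}.
\]
The law of $M(x)$ depends neither on $x$ nor on $\beta$.

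\begin{lemma}\label{gap}
Almost surely the following hold for every $x$.
\begin{enumerate}[(i)]
\item For all large $r$, every edge that the invasion from $x$ adds after it has added a vertex outside $\Lambda_r(x)$ has excess at most $r^{-1/(5d)}$.
\item $M(x)<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $x=0$. Combine Lemma \ref{seed} with Corollary \ref{ray} for $n=m(r)$ and a union bound over $\Lambda_r$. Outside an event negligible in $r$, the invasion adds a vertex $z$ with $\cC(z)\to_{m(r)^{-1+\delta}}\infty$ before it leaves $\Lambda_r$. Since $m(r)^{-1+\delta}\leq r^{-1/(5d)}$ for large $r$, the Borel--Cantelli lemma gives (i).

The probability that two edges in $\Lambda_r$ have labels within $r^{-2d-2}$ of each other is at most $Cr^{-2}$. So almost surely this happens for only finitely many $r$. Let $r_n:=1+\max\{|v|:v\in A_{n-1}\}$. Then $\partial A_{n-1}$ lies in $\Lambda_{r_n}$, and $n\leq(2r_n)^d$. By (i), for all large $n$,
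\[
X_n^\kappa\leq(r_n-2)^{-3d}\leq r_n^{-2d-2}\leq\min\{X_n'-X_n,\ Cn^{-2}\}.
\]
This gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{tFPP}]
Choose $M\geq1$ with $\PP[M(0)>M]\leq\epsilon/3$. By Theorem \ref{tMSF}, choose $r_0\geq1$ such that $\PP[0\sim y]\leq\epsilon/3$ for $|y|\geq r_0$. Choose $\beta_0\geq\kappa$ so large that
\begin{equation}\label{beta}
\beta_0e^{1/u}u^\kappa>4M\log(2Mu^{-\kappa})\qquad\text{for all }u\in(0,1].
\end{equation}
Let $\beta\geq\beta_0$. Then $\varphi(u)u^{-\kappa}$ is increasing on $(0,1]$, as one sees from its logarithmic derivative.

Fix $y$ with $|y|\geq r_0$. Let $\Gamma_0\subset\cI(0)$ and $\Gamma_y\subset\cI(y)$ be infinite paths from $0$ and $y$, chosen by some fixed rule, and put $\Gamma:=\Gamma_0\cup\Gamma_y$. We work on the event
\[
\{0\not\sim y,\ M(0)\leq M,\ M(y)\leq M\},
\]
which has probability at least $1-\epsilon$. On this event $\Gamma_0$ and $\Gamma_y$ are disjoint, and $T(\Gamma)\leq2M\varphi(1)<\infty$.

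\medskip
\textbf{Step 1.} \emph{Almost surely $T(0,y)\leq T(\Gamma)$.} Let $r>|y|$ be large, and put $u:=r^{-1/(5d)}$. Let $v$ be the first vertex of $\Gamma_0$ outside $\Lambda_r$, and $v'$ the first vertex of $\Gamma_y$ outside $\Lambda_r(y)$. Both lie in $\Lambda_{2r}$. By Lemma \ref{gap}(i), each starts an infinite path of $u$-edges. Apply item (\ref{unique}) of Section \ref{classic} with $p=p_c+u$. Except with probability $o(1)$, a path of $u$-edges joins $v$ to $v'$ in $\Lambda_{(2r)^a}$. In that case
\[
T(0,y)\leq T(\Gamma)+Cr^{ad}\exp\big(-\beta\exp(r^{1/(5d)})\big).
\]
Now let $r\to\infty$.

\medskip
\textbf{Step 2.} \emph{Every path $\gamma$ from $0$ to $y$ has $T(\gamma)>T(\Gamma)$.} Since clusters are finite, $\Gamma$ has infinitely many closed edges, and their excesses tend to $0$. So $\Gamma\setminus\gamma$ has an edge $e$ of largest excess $u>0$. By symmetry assume that $e\in\Gamma_0$, say $e=e_n(0)$. By the monotonicity of $\varphi(u)u^{-\kappa}$,
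\begin{equation}\label{cheap}
T(\Gamma\setminus\gamma)\leq\varphi(u)u^{-\kappa}\sum_{f\in\Gamma}X(f)^\kappa\leq2Mu^{-\kappa}\varphi(u).
\end{equation}

The set $A:=A_{n-1}(0)$ contains $0$ and no vertex of $\Gamma_y$. The path $\Gamma_0$ leaves $A$ through $e$ and does not return. Hence $e$ is the only edge of $\Gamma$ in $\partial A$. The path $\gamma$ must leave $A$ and does not use $e$. So it contains an edge $e'\in\partial A\setminus\Gamma$, and
\[
X(e')\geq X_n'(0)\geq u+\eta,\qquad\text{where }\eta:=u^\kappa/M\leq1.
\]
We have $1/u-1/(u+\eta)\geq\eta/2$ and $1-e^{-\eta/2}\geq\eta/4$. Therefore, by \eqref{beta},
\[
\frac{t(e')}{\varphi(u)}\geq\exp\big(\beta(e^{1/u}-e^{1/(u+\eta)})\big)\geq\exp\Big(\frac{\beta e^{1/u}u^\kappa}{4M}\Big)>2Mu^{-\kappa}.
\]
Together with \eqref{cheap}, this gives $T(\gamma\setminus\Gamma)>T(\Gamma\setminus\gamma)$, that is, $T(\gamma)>T(\Gamma)$.

\medskip
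The two steps show that $T(0,y)=T(\Gamma)$ and that no path attains this value. The last assertion of the theorem follows from the ergodic theorem, applied to the translates of the pair $(0,y)$.
\end{proof}

\end{document}
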